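\documentclass[twocolumn,amsfonts,amsmath,amssymb,prb]{revtex4}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\begin{document}

\title{Exact continuum of extended states in one-dimensional random chains of P\"oschl-Teller wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any finite or infinite chain of well separated resonant P\"oschl-Teller wells becomes exactly transparent at all positive energies after a correction that is exponentially small in the spacing, uniformly in the length. The corrected potential retains the whole sequence of wells. This gives mixing random potentials, with exponentially decaying correlations and infinite entropy, whose spectrum is purely absolutely continuous on the positive half-line. In fact every aperiodic ergodic flow is realized by a potential with this spectral property. Without the correction, the Lyapunov exponent of a hard-rod gas of wells is positive at almost every energy.
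\end{abstract}
\maketitle

Disorder is expected to localize every state of a particle moving along a line \cite{And}, and the work of Kotani \cite{Kot84} shows how little room there is for exceptions. A stationary ergodic potential has absolutely continuous (a.c.) spectrum only if the Lyapunov exponent $\lambda(E)$, the inverse localization length, vanishes on a set of positive measure. This forces the potential on a half-line to determine all the rest, and many random potentials that are deterministic in this sense still have no a.c.\ spectrum \cite{KKS}. Correlations can produce isolated extended states \cite{DWP}, or cancel $\lambda$ on an interval to lowest order in the disorder \cite{IK}. For stealthy hyperuniform scatterers the cancellation has recently been carried through third order, but a fourth-order term was found to survive \cite{YVT}. Perfectly transmitting disordered profiles have been designed that are either complex or limited to a narrow frequency range \cite{KHP}, and supersymmetry has been used to disorder a crystal while preserving its bands \cite{Yu}. Rodr\'{\i}guez and Cerver\'o \cite{RC} proposed a simpler mechanism: a random chain of resonant P\"oschl-Teller wells, each of which is transparent by itself. Their argument replaces each well by its asymptotic transmission matrix at a finite cut-off. They tested this approximation numerically on up to $400$ wells, and saw a small loss of transmission that seemed to grow with the length.

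Exact results have come from two directions. The reflectionless potentials of Kay and Moses \cite{KM} have limits with infinitely many bound states that keep their a.c.\ spectrum \cite{Mar,GKZ,Ryb}, and stationary ergodic families of such limits are known \cite{JZ}. These potentials are specified by spectral data rather than by the arrangement of their wells. Closest to our point of view, Doyon \cite{Doy} has assigned positions to the solitons of a finite multisoliton profile and has shown, under conditions on their spectral parameters and density, that the profile in a mesoscopic region depends essentially on the solitons lying there. In the other direction, Avila \cite{Avi} disproved the conjecture that a.c.\ spectrum requires almost periodicity by constructing a weakly mixing example (see also Ref.~\onlinecite{DY}). He also raised the question of whether some stronger property of the dynamics would exclude a.c.\ spectrum. To our knowledge, no strongly mixing example and no example of positive entropy has been given.

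In this work we show that the transparency proposed in Ref.~\onlinecite{RC} fails in the thermodynamic limit for a natural ensemble, but that an exponentially small change of the potential makes it exact for every well separated sequence of wells. It follows that, in the continuum, no measure-theoretic property of an aperiodic ergodic flow can exclude a.c.\ spectrum.

Let us consider $H_V=-\rmd^2/\rmd x^2+V$, in units where $\hslash^2=2m$, and the resonant wells
\begin{equation}
U_{\alpha,\ell}(x)=-\frac{\ell(\ell+1)\alpha^2}{\cosh^2(\alpha x)},\qquad \ell=1,2,\ldots,
\end{equation}
whose bound states have energies $-n^2\alpha^2$, $n=1,\ldots,\ell$. Fix $0<\alpha_-<\alpha_+$ and an integer $\ell_+\geqslant1$, and put $\beta=2\ell_+\alpha_+$. A chain $\omega$ is a finite or infinite collection of triples $(x_j,\alpha_j,\ell_j)$ with $\alpha_j\in[\alpha_-,\alpha_+]$, $\ell_j\leqslant\ell_+$ and $|x_i-x_j|\geqslant D$ for $i\neq j$. Its bare potential is
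\begin{equation}
W_\omega=\sum_jU_j,\qquad U_j(x)=U_{\alpha_j,\ell_j}(x-x_j).
\end{equation}
We shall prove that there are positive constants $D_0$, $C$, $\gamma$, depending only on $\alpha_\pm$ and $\ell_+$, and a rule assigning a real potential $V_\omega$ to every chain with $D\geqslant D_0$, with the following properties.

(i) The rule is one-to-one, commutes with translations, and satisfies
\begin{equation}
\sup_x|V_\omega(x)-W_\omega(x)|\leqslant C\rme^{-\gamma D}.
\label{eq:close}
\end{equation}
If $\omega$ and $\omega'$ have the same wells centred in $(x-r,x+r)$, then
\begin{equation}
|V_\omega(x)-V_{\omega'}(x)|\leqslant C\rme^{-\gamma r}.
\label{eq:local}
\end{equation}

(ii) For every chain and every $k>0$, the equation $H_{V_\omega}\psi=k^2\psi$ has a solution with current $\mathrm{Im}\,(\bar\psi\psi')=k$ and
\begin{equation}
\frac{k^2}{k^2+\beta^2}\leqslant|\psi(x)|^2\leqslant1\qquad\text{for all }x.
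\label{eq:flat}
\end{equation}
The spectrum contains $[0,\infty)$ and is purely a.c.\ there. Every finite chain has transmission probability $T(k)=1$ exactly.

(iii) If $\omega$ is stationary and ergodic, then $\lambda(E)=0$ for all $E>0$, and the translation flow of $V_\omega$ is isomorphic to that of $\omega$. Independent species and spacings can be chosen so that $V_\omega$ is mixing, has infinite entropy and has exponentially decaying correlations. Every aperiodic ergodic flow on a standard probability space is isomorphic to the translation flow of some such $V_\omega$.

Our starting point is the family of Kay-Moses potentials $V=-2(\ln\tau)''$, with
\begin{equation}
\tau=\sum_{S}\prod_{n\in S}\rme^{-2\kappa_n(x-y_n)}\prod_{\substack{n,m\in S\\ n<m}}\left(\frac{\kappa_n-\kappa_m}{\kappa_n+\kappa_m}\right)^{2},
\label{eq:tau}
\end{equation}
where $S$ runs over the subsets of $\{1,\ldots,N\}$, the $\kappa_n>0$ are distinct and the $y_n$ are real. We use the following classical facts \cite{KM,GGKM,DT}. These are precisely the exponentially decaying potentials with zero reflection coefficient. Their eigenvalues are $-\kappa_n^2$, the potential determines the $2N$ parameters up to ordering, and the normalized bound states $\phi_n$ satisfy
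\begin{equation}
V=-4\sum_n\kappa_n\phi_n^2.
\label{eq:trace}
\end{equation}
The well $U_{\alpha,\ell}$ belongs to this family, with $\kappa_n=n\alpha$. Equation \eqref{eq:trace} is also the Euler-Lagrange equation of the Lieb-Thirring inequality with exponent $3/2$ \cite{FGL}. We shall treat it as a self-consistency condition and solve it near $W_\omega$, by the gluing method familiar from multibump solutions of elliptic equations \cite{Ang}. That method normally leaves residual equations which constrain the positions of the bumps. The main point of the proof is that here they hold identically.

Below, $\|\cdot\|$ is the supremum norm on bounded continuous functions. The constant $C$ may grow and $\gamma$ may shrink a finite number of times, always independently of the chain and of the small radius $\delta$ introduced next. We say that an integral operator $K$ has \emph{size} $\varepsilon$ if $|K(x,y)|\leqslant\varepsilon\rme^{-\gamma|x-y|}$, and that it is \emph{attached} to $x_j$ if $|K(x,y)|\leqslant C\rme^{-\gamma|x-x_j|-\gamma|y-x_j|}$. The triangle inequality gives three rules. Sizes multiply under composition, up to a factor $C$. If $K$ has a small size $\varepsilon$, then $(1+K)^{-1}-1$ has size $C\varepsilon$, by the Neumann series. If $A_j$ and $B_j$ are attached to $x_j$, then $\sum_jA_j$ has size $C$ and $\sum_{i\neq j}B_iA_j$ has size $C\rme^{-\gamma D}$.

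Let us first put \eqref{eq:trace} in a form that makes sense for infinite chains. Let $\Gamma$ be the counterclockwise circle with diameter $[-\beta^2,-\alpha_-^2/2]$, and let $G_V(x,y;z)$ be the kernel of $(H_V-z)^{-1}$. We claim that, for $\delta$ small and $D$ large,
\begin{equation}
|G_V(x,y;z)|\leqslant C\rme^{-\gamma|x-y|},\qquad z\in\Gamma,
\label{eq:green}
\end{equation}
whenever $V=W_\omega+u$ with $\|u\|\leqslant\delta$, even for complex $u$. For $V=0$ this is immediate. For a single well it follows from the Jost solutions, which are $\rme^{\pm\rmi kx}$ times polynomials in $\tanh\alpha x$ and whose Wronskian stays away from zero for $k^2\in\Gamma$. In general, let $x_{j(y)}$ be a centre nearest to $y$ and put $G^0(x,y)=G_{U_{j(y)}}(x,y;z)$. Then $(H_V-z)G^0=1+K$, where
\[
K(x,y)=[V(x)-U_{j(y)}(x)]\,G^0(x,y).
\]
All the other centres are at least $D/2$ away from $y$, so $K$ has size $C(\delta+\rme^{-\gamma D})$. Hence $G^0(1+K)^{-1}$ is a right inverse of $H_V-z$ that obeys \eqref{eq:green}. It is the inverse because $H_V-z$ equals its transpose.

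With the principal square root, we now define
\begin{equation}
F(V)(x)=\frac{2}{\pi\rmi}\oint_\Gamma\sqrt{-z}\;G_V(x,x;z)\,\rmd z.
\label{eq:F}
\end{equation}
This map is analytic in $u$ and real for real $V$. For a real decaying potential the residue theorem gives $F(V)=-4\sum\kappa_n\phi_n^2$, summed over the eigenvalues inside $\Gamma$. In particular $F(U_j)=U_j$, and the equation to be solved is $V=F(V)$. The derivative of $F$ has the symmetric kernel
\[
M_V(x,y)=-\frac{2}{\pi\rmi}\oint_\Gamma\sqrt{-z}\;G_V(x,y;z)^2\,\rmd z,
\]
and $M_0=0$ by Cauchy's theorem. For any two potentials obeying \eqref{eq:green}, the resolvent identity yields
\begin{align}
|F(V)-F(\tilde V)|(x)&\leqslant C\,I(x),\label{eq:locF}\\
|M_V-M_{\tilde V}|(x,y)&\leqslant C\rme^{-\gamma|x-y|}I(x),\label{eq:locM}
\end{align}
where $I(x)=\int\rme^{-\gamma|x-s|}|V(s)-\tilde V(s)|\,\rmd s$. Taking $\tilde V=0$ shows that $M_{U_j}$ is attached to $x_j$. Taking for $\tilde V$ the well nearest to $x$, and writing $W=W_\omega$, we find that
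\begin{gather}
\|W-F(W)\|\leqslant C\rme^{-\gamma D},\label{eq:approx}\\
M_{W+u}-\sum_jM_{U_j}\ \text{ has size }\ C(\|u\|+\rme^{-\gamma D}).\label{eq:Msum}
\end{gather}

Next we count the zero modes of a single well $U=U_j$, a question related to the stability of multisolitons \cite{MS}. Let $\mathcal N_j$ be the null space of $1-M_U$ in real $L^2$. Its elements are bounded and decay exponentially, since $M_U$ is attached to $x_j$. For $v\in\mathcal N_j$, let a dot denote the derivative at $\varepsilon=0$ for the potential $U+\varepsilon v$. Ordinary perturbation theory gives functions $\dot\phi_n$ in the Sobolev space $H^2$ with
\begin{gather}
v=M_Uv=-4\sum_{n=1}^{\ell_j}\left(\dot\kappa_n\phi_n^2+2\kappa_n\phi_n\dot\phi_n\right),\label{eq:zero}\\
\dot\phi_n''=(U+\kappa_n^2)\dot\phi_n+(v+2\kappa_n\dot\kappa_n)\phi_n.\nonumber
\end{gather}
Suppose that all the $\dot\kappa_n$ vanish. Eliminating $v$, the vector $Y=(\dot\phi_n)$ obeys $Y''=J(x)Y$, with
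\[
J_{nm}=(U+\kappa_n^2)\delta_{nm}-8\kappa_m\phi_n\phi_m.
\]
The symmetric part of $J$ is positive definite to the right of some point $X$. If $Y(X)=0$, integration by parts gives $\int_X^\infty(|Y'|^2+Y\cdot JY)\,\rmd x=0$. Then $Y$ vanishes on $[X,\infty)$, hence everywhere, and $v=0$. Thus $v$ is determined by the numbers $\dot\kappa_n$ and $\dot\phi_n(X)$, which depend linearly on it, and
\begin{equation}
\dim\mathcal N_j\leqslant2\ell_j.
\label{eq:dim}
\end{equation}
Equation \eqref{eq:zero} also shows that $v'$ is continuous and decays exponentially.

Let $\Pi_j$ be the orthogonal projection onto $\mathcal N_j$ and put $A_j=\Pi_j-M_{U_j}$. This operator is compact and self-adjoint, and $1+A_j$ has no null vector. Therefore $1+A_j$ has an inverse $1+B_j$. The operators $\Pi_j$ and $A_j$ are attached to $x_j$, and so is $B_j$, by the Cauchy-Schwarz inequality applied to
\[
B_j=-A_j+A_j(1+A_j)^{-1}A_j.
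\]
The constants are uniform, because translations and dilations reduce all the wells to the $\ell_+$ cases with $\alpha=1$.

We can now construct the potential. Put $\Pi=\sum_j\Pi_j$ and $Q=1+\sum_jB_j$, and consider the modified equation
\begin{equation}
\Phi_\omega(u)\equiv W+u-F(W+u)+\Pi u=t.
\label{eq:mod}
\end{equation}
For an infinite chain we take $t=0$. For a finite chain we allow any small $t$ in $\mathcal N=\sum_j\mathcal N_j$. By \eqref{eq:Msum}, the derivative $L$ of $\Phi_\omega$ differs from $1+\sum_jA_j$ by an operator of size $C(\delta+\rme^{-\gamma D})$. Since $(1+B_j)(1+A_j)=1$, both $QL-1$ and $LQ-1$ have size $C(\delta+\rme^{-\gamma D})$. In particular $Q$ is injective, and \eqref{eq:mod} is equivalent to the fixed point problem for
\[
\mathcal T(u)=u-Q[\Phi_\omega(u)-t],
\]
whose derivative is $1-QL$. We fix $\delta$ small and $D_0$ large so that this derivative has norm at most $1/2$ for $\|u\|\leqslant\delta$. The same choice can be made to work in every norm $\|f/w\|$ whose weight lies between two positive constants and obeys $w(x)\leqslant w(y)\rme^{\gamma|x-y|/2}$. By \eqref{eq:approx}, $\|\mathcal T(0)\|\leqslant C(\rme^{-\gamma D}+\|t\|)$. Hence, for $D_0$ large, there is $t_0>0$ independent of the chain such that \eqref{eq:mod} has exactly one solution $u(t)$ with $\|u\|\leqslant\delta$ whenever $\|t\|<t_0$. This solution is real, is analytic in $t$, determines $t$ through \eqref{eq:mod}, and satisfies $\|u(t)\|\leqslant C(\rme^{-\gamma D}+\|t\|)$. We define
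\begin{equation}
V_\omega=W_\omega+u(0).
\end{equation}
The bound \eqref{eq:close} and the covariance under translations follow at once, and the empty chain has $V_\omega=0$.

To prove \eqref{eq:local}, let $u$ and $u'$ be the corrections of two chains, and let $\Sigma$ be the set of centres of the wells that belong to only one of them. Since $\Phi_{\omega'}(u')=0$,
\[
u-u'=\mathcal T(u)-\mathcal T(u')-Q[\Phi_\omega(u')-\Phi_{\omega'}(u')],
\]
where $\mathcal T$ and $Q$ refer to $\omega$. The functions $W_\omega-W_{\omega'}$ and $(\Pi_\omega-\Pi_{\omega'})u'$ are bounded by $C\rme^{-\gamma'\mathrm{dist}(x,\Sigma)}$ for a fixed small $\gamma'>0$. By \eqref{eq:locF}, so is the last term above. Using the contraction property with the weight $w=\max\{\varepsilon,\rme^{-\gamma'\mathrm{dist}(x,\Sigma)}\}$ and letting $\varepsilon\to0$, we obtain the same bound for $u-u'$, and \eqref{eq:local} follows.

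Let us now show that $V_\omega$ solves the unmodified equation $V=F(V)$. We begin with a finite chain and put $N=\sum_j\ell_j$. Fix $\eta\in(0,\delta)$, independent of the chain, such that $\|v\|<\eta$ implies $\|\Pi v\|<t_0$. Increase $D_0$ so that $\|u(0)\|\leqslant\eta/4$ for all chains. Call $\omega$ \emph{good} if there is a continuous one-to-one family of real solutions of $V=F(V)$, parametrized by a nonempty open subset of $\mathbb R^{2N}$, all satisfying $\|V-W_\omega\|<\eta$.

Suppose that $\omega$ is good. For each member of the family, $V-W$ solves \eqref{eq:mod} with $t=\Pi(V-W)$, so $V=W+u(t)$ by uniqueness. The map from the parameters to $t$ is therefore continuous and one-to-one. It takes values in $\mathcal N$, whose dimension is at most $2N$ by \eqref{eq:dim}. By Brouwer's theorem on invariance of domain, $\dim\mathcal N=2N$ and the image is open. The analytic function
\[
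t\longmapsto W+u(t)-F\big(W+u(t)\big)
\]
thus vanishes on an open set, and hence on the whole ball $\|t\|<t_0$. This has two consequences. First, $V_\omega=F(V_\omega)$. Second, for $t$ near zero the potentials $W+u(t)$ form a $2N$-parameter family of solutions within $\eta/2$ of $W_\omega$. So every chain $\omega'$ with the same $N$ and $\|W_{\omega'}-W_\omega\|<\eta/2$ is also good.

Two finite chains with the same ordered list $\ell_1,\ell_2,\ldots$ are joined by a straight path in the variables $(x_j,\alpha_j)$. Along it the spacings remain at least $D_0$ and $W$ varies continuously, so goodness passes from one end to the other in finitely many steps. It is then enough to find one good chain for each list. Choose the $\alpha_j$ so that the $N$ numbers $n\alpha_j$, $n\leqslant\ell_j$, are distinct, and take $x_j=js$ with $s$ large. In \eqref{eq:tau} use these numbers as the $\kappa$'s, and let the $y$'s belonging to well $j$ be $js$ plus constants. Where $x_j$ is the nearest centre, retain only the subsets $S$ that contain every index of the wells to the right and none of the wells to the left. The remaining terms have relative weight $O(\rme^{-\alpha_-s})$. Up to the exponential of a linear function, the retained terms add up to the function $\tau$ of the $\ell_j$ indices of well $j$, with their $y$'s shifted by amounts independent of $s$. We choose the constants so that this is the function $\tau$ of $U_j$. Now $(\ln\tau)''$ is the variance of $\sum_{n\in S}2\kappa_n$ when each $S$ is weighted by its term in \eqref{eq:tau}. Therefore $\|V-W\|=O(\rme^{-\alpha_-s})$. For large $s$, small variations of the $2N$ parameters $(\kappa_n,y_n)$ provide the required family, by \eqref{eq:trace}.

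All finite chains are thus good. For an infinite chain, \eqref{eq:local} shows that $V_\omega$ is the bounded, locally uniform limit of the potentials of its finite pieces, and \eqref{eq:locF} carries the identity $V=F(V)$ to the limit. Comparison with \eqref{eq:mod} gives in all cases
\begin{equation}
V_\omega=F(V_\omega),\qquad \Pi u=0,
\label{eq:exact}
\end{equation}
where $u=V_\omega-W_\omega$.

To complete (i) we check that the correction erases no information. Applying $\Pi_i$ to $\Pi u=0$ gives $\Pi_iu=-\sum_{j\neq i}\Pi_i\Pi_j(\Pi_ju)$. Hence $\sup_i\|\Pi_iu\|\leqslant C\rme^{-\gamma D}\sup_j\|\Pi_ju\|$, and every $\Pi_ju$ vanishes. Suppose that $V_\omega=V_{\omega'}$, and mark with primes the quantities belonging to $\omega'$. By \eqref{eq:close}, the wells of the two chains pair off, with $\|U_j-U_j'\|\leqslant C\rme^{-\gamma D_0}$. Distinct parameters give distinct wells, so by compactness $\ell_j=\ell_j'$ for large $D_0$, and
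\[
\Delta=\sup_j\big(|x_j-x_j'|+|\alpha_j-\alpha_j'|\big)
\]
is as small as we wish. The regularity of the zero modes makes $\Pi_j$ Lipschitz in $(x_j,\alpha_j)$. Since $W-W'=u'-u$,
\[
\|\Pi_j(W-W')\|=\|(\Pi_j-\Pi_j')u'\|\leqslant C\rme^{-\gamma D_0}\Delta.
\]
On the other hand, differentiating $F(U_j)=U_j$ shows that $\partial U_j/\partial x_j$ and $\partial U_j/\partial\alpha_j$ lie in $\mathcal N_j$. By Taylor's formula,
\[
\Pi_j(W-W')=(x_j-x_j')\frac{\partial U_j}{\partial x_j}+(\alpha_j-\alpha_j')\frac{\partial U_j}{\partial\alpha_j}
\]
up to an error $O(\Delta^2+\rme^{-\gamma D_0}\Delta)$. These two derivatives are linearly independent, one being odd and the other even about $x_j$. Taking the supremum over $j$ gives $\Delta\leqslant C(\Delta+\rme^{-\gamma D_0})\Delta$, so $\Delta=0$ once $D_0$ is large enough.

We turn to the electronic states, for which the argument is classical \cite{GD,Mar,GKZ}. For a finite chain, $V=V_\omega$ decays exponentially, as follows from \eqref{eq:local} by comparison with the empty chain. By \eqref{eq:exact} it then satisfies \eqref{eq:trace}, with a finite sum and all $\kappa_n<\beta$. Put
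\begin{equation}
R(x,z)=1-\sum_n\frac{2\kappa_n\phi_n(x)^2}{z+\kappa_n^2}.
\label{eq:R}
\end{equation}
The operator $\partial^3-4(V-z)\partial-2V'$ sends $\phi_n^2$ to $4(z+\kappa_n^2)(\phi_n^2)'$ and sends $1$ to $-2V'$. By \eqref{eq:trace} it annihilates $R$. Multiplying by $2R$ and integrating from infinity,
\begin{equation}
2RR''-R'^2-4(V-z)R^2=4z.
\label{eq:first}
\end{equation}
For $z=k^2>0$ this forbids zeros of $R$, so $0<R\leqslant1$. Letting $k\to0$ gives $\sum_n2\phi_n^2/\kappa_n\leqslant1$, and inserting this in \eqref{eq:R} gives $R\geqslant k^2/(k^2+\beta^2)$. Equation \eqref{eq:first} is exactly the condition for
\begin{equation}
\psi(x)=\sqrt{R(x,k^2)}\,\exp\left(\rmi k\int_0^x\frac{\rmd y}{R(y,k^2)}\right)
\label{eq:psi}
\end{equation}
to solve the Schr\"odinger equation. This solution carries the current $k$ and obeys \eqref{eq:flat}. It is asymptotic to a multiple of $\rme^{\rmi kx}$ at both ends, so $T(k)=1$. For nonreal $z$, the bounded solutions of the third-order equation are the multiples of $G_V(x,x;z)$, the normalized product of the two Jost solutions. Comparing limits at infinity,
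\begin{equation}
G_V(x,x;z)=\frac{R(x,z)}{2\sqrt{-z}}.
\label{eq:diag}
\end{equation}

For $z$ outside $\Gamma$, Eq.~\eqref{eq:R} can be written as
\[
R(x,z)=1+\frac1{\pi\rmi}\oint_\Gamma\frac{\sqrt{-\zeta}\;G_V(x,x;\zeta)}{z-\zeta}\,\rmd\zeta,
\]
and we take this as the definition for infinite chains. It obeys the estimate \eqref{eq:locF}, uniformly in $z\geqslant0$. When an infinite chain is approached by its finite pieces, $R$ and $\psi$ therefore converge locally uniformly, and by the differential equation so does $\psi'$. The Green's function at nonreal $z$ converges by the resolvent identity. Thus \eqref{eq:flat}, \eqref{eq:psi} and \eqref{eq:diag} hold for every chain. Since $R$ is analytic near $[0,\infty)$, Stieltjes inversion of \eqref{eq:diag} shows that the local spectral measure at any $x$, restricted to $[0,\infty)$, is
\begin{equation}
\frac{R(x,E)}{2\pi\sqrt E}\,\rmd E.
\label{eq:ldos}
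\end{equation}
There is no atom at $E=0$, because $G_V=O(|z|^{-1/2})$ there. The density is positive and there is no singular part, which proves (ii). Moreover, $\psi$ and $\bar\psi$ are bounded together with their derivatives, and their Wronskian has modulus $2k$. The transfer matrix between any two points is then bounded by a constant depending only on $k$, $\alpha_\pm$ and $\ell_+$, and $\lambda(k^2)=0$.

Now let the chain be random, stationary and ergodic. The map $\omega\mapsto V_\omega$ is Borel, being a limit of iterates of $\mathcal T$. It is one-to-one, so it has a Borel inverse on its image, and it is an isomorphism of the two translation flows. Let $a(r)$ be the supremum of $|P(A\cap B)-P(A)P(B)|$ over events $A$ determined by the wells with $x_j\leqslant0$ and $B$ determined by those with $x_j\geqslant r$. By \eqref{eq:local}, deleting the wells farther than $r/3$ from a point changes the potential there by an exponentially small amount. The covariance inequality for bounded variables then gives
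\begin{equation}
|\mathrm{Cov}\,(V_\omega(0),V_\omega(r))|\leqslant C\left[\rme^{-\gamma r}+a(r/3)\right].
\end{equation}
Take, for example, the stationary \emph{hard-rod gas}: the species $(\alpha_j,\ell_j)$ are independent and identically distributed, and the spacings are $D$ plus independent exponential variables with a common mean. The distance to the last centre on the left, capped at $D$, is a Markov process. From any initial state it equals $D$ after a length $D$ with probability bounded below, so $a(r)$ decays exponentially by Doeblin's argument. This flow is therefore mixing. Its entropy is infinite by Abramov's formula, since the spacings are independent and have a continuous law.

For the last claim in (iii) we use Rudolph's theorem \cite{Rud}: given $p,q>0$ with $p/q$ irrational, every aperiodic ergodic flow has a cross-section whose return times take only the values $p$ and $q$. Choose $p,q\geqslant D_0$ and a Borel injection of the section into $[\alpha_-,\alpha_+]$. Whenever an orbit meets the section, place a well with $\ell=1$ whose parameter $\alpha$ is the image of the point visited. The resulting chain determines the point of the flow, and this proves (iii). Bernoulli flows, in particular, are compatible with a.c.\ spectrum. There is no conflict with Kotani's determinism theorem. The potential on a half-line does determine the rest, but by \eqref{eq:local} it records distant wells only through exponentially small changes.

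The density of states of a stationary chain also follows. Per unit length and per unit $k$, Eq.~\eqref{eq:ldos} gives $g(k)=\mathbb E\,R(0,k^2)/\pi$. Comparing with the nearest well as in \eqref{eq:approx}, $R-1$ equals the sum of the corresponding single-well expressions \eqref{eq:R} up to $O(\rme^{-\gamma D})$. If $\rho$ is the number of wells per unit length and the brackets denote the average over species, the normalization of the $\phi_n$ yields
\begin{equation}
g(k)=\frac1\pi-\frac{2\rho}{\pi}\left\langle\sum_{n=1}^{\ell}\frac{n\alpha}{k^2+n^2\alpha^2}\right\rangle+O(\rme^{-\gamma D}),
\end{equation}
uniformly in $k>0$. When all cells have the same length, the leading terms are the formula proposed in Ref.~\onlinecite{RC}.

It remains to ask whether so small a correction is really needed. We show that, for the hard-rod gas, the bare potential $W_\omega$ has $\lambda(E)>0$ for almost every $E$. We use Kotani's support theorem \cite{Kot84,Kot85,Rem}. If a bounded ergodic potential has $\lambda=0$ on a set $Z$, then every potential in the support of its law, for locally uniform convergence, is reflectionless on $Z$. This means that its Weyl functions satisfy $m_+(E+\rmi0)=-\overline{m_-(E+\rmi0)}$ for almost every $E\in Z$. Suppose that $Z$ has positive measure. Since the spacings are unbounded, the support contains the zero potential, so $Z$ lies in $[0,\infty)$ up to a null set. It also contains a pair of equal wells $U_{\alpha,\ell}(x)+U_{\alpha,\ell}(x-d)$ with $d>D$. The reflection coefficient of this pair is analytic for $k>0$ and vanishes for almost every $k^2\in Z$, so it vanishes identically. The pair is then a Kay-Moses potential, and the solutions of its Schr\"odinger equation are meromorphic in $x$ at every energy. By the criterion of Duistermaat and Gr\"unbaum \cite{DG}, the Laurent expansion of such a potential at a pole has no linear term. At $x=\rmi\pi/2\alpha+y$, however, the pair equals
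\[
\ell(\ell+1)\alpha^2\left[\frac1{\sinh^2\alpha y}+\frac1{\sinh^2\alpha(y-d)}\right].
\]
The first term is even in $y$ and the second has a nonzero derivative at $y=0$, a contradiction. Cutting off the wells does not help. The support then contains a single truncated well, which cannot be a Kay-Moses potential because it is not analytic.

The same theorem applies to the corrected hard-rod gas, whose support contains the zero potential by \eqref{eq:local}. Hence $\lambda(E)>0$ for almost every $E<0$, and its a.c.\ spectrum is exactly $[0,\infty)$.

In summary, every sufficiently well separated sequence of resonant P\"oschl-Teller wells lies exponentially close to a potential that is transparent at all positive energies and that encodes the sequence completely. This holds for any length and any statistics, and it extends the known range of a.c.\ spectrum from weakly mixing flows to all aperiodic ergodic flows. The result has limits. We have not computed the threshold $D_0$, the construction does not cover tight-binding lattices, and, unlike in Avila's example, the negative part of the spectrum need not be absolutely continuous. The transparency is also finely tuned, as the bare chain shows. For an experiment with graded heterostructures or waveguides, the useful feature is that the required profile comes from a contracting iteration and depends, up to exponentially small terms, only on the neighbouring wells.

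\end{document}
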